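\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\CG}{\mathcal G}
\newcommand{\CW}{\mathcal W}
\newcommand{\CS}{\mathcal S}
\newcommand{\CV}{\mathcal V}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bi}{\boldsymbol i}
\newcommand{\bff}{\mathbf f}
\newcommand{\abs}[1]{\lvert#1\rvert}
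\renewcommand{\Re}{\mathrm{Re}}

\begin{document}

\title[Critical Values of Exterior Square $L$-functions]{Cohomological Test Vectors and Critical Values of Exterior Square $L$-functions of $\GL_N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_N$, $N\ge3$, over a totally real field. We study the critical values of its exterior square $L$-function twisted by characters of finite order, with no assumption of self-duality or on ramification. We (1) construct polynomial cohomological test vectors for the real Bump--Friedberg integral; (2) evaluate the resulting archimedean modular symbols and show that they do not vanish; (3) prove the algebraicity of the product of a standard and an exterior square critical value, divided by a Betti--Whittaker period and explicit factors. This gives the period relations predicted by Deligne and Blasius for the exterior square. The result is unconditional for odd $N$. For even $N$ it needs one nonzero standard critical value, which exists whenever there is a non-central critical point, and for $4\mid N$ two near-central values attached to certain self-dual twists are excluded.
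\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The two-variable integral introduced by D. Bump and S. Friedberg in 1990 \cite{BF} represents the product of the standard and the exterior square $L$-functions of a cuspidal representation of $G=\GL_N$. We begin with its local factors. Throughout, $\bi=\sqrt{-1}$, $N\ge3$, and
\[
n=\lfloor N/2\rfloor,\qquad r=N-n,\qquad b=nr,\qquad \kappa=\tfrac{N+1}2-r\in\{0,\tfrac12\}.
\]
Let $V$ be the space of row vectors with basis $e_1,\dots,e_N$. Let $V^+$ be spanned by the $e_i$ with $i\equiv N \pmod 2$ and $V^-$ by the others, and put $H=\GL(V^+)\times\GL(V^-)\simeq\GL_r\times\GL_n$. The two blocks of $h\in H$ are written $h_+,h_-$, and also $h_o,h_e$ when we name them by the parity of their indices. Let $U$ be the upper triangular unipotent subgroup of $G$. For characters $\zeta_1,\zeta_2$ of a local field, set
\[
\theta(h)=\big(\zeta_1\abs{\cdot}^{-\kappa}\big)(\det h_o/\det h_e)\,\zeta_2(\det h_e).
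\]
The local integral of a Whittaker function $W$ and a Schwartz function $\Phi'$ on $V^+$ is
\begin{equation}\label{eq:BF}
\Psi(W,\Phi')=\int_{(U\cap H)\backslash H}W(h)\,\Phi'(e_Nh)\,\theta(h)\,dh .
\end{equation}
The following facts are known.
\begin{enumerate}
\item For unramified $p$-adic data, \eqref{eq:BF} equals $L(0,\pi\otimes\zeta_1)L(0,\pi,\wedge^2\otimes\zeta_2)$ \cite{BF}.
\item The same holds for spherical data over $\R$, by E. Stade \cite[Theorem 3.3]{St}; see also \cite{HJ}.
\item The general archimedean theory, including a comparison with an open orbit integral, is due to Y. Jin, D. Liu and B. Sun \cite{JLS}.
\end{enumerate}

Now let $\Pi$ be a regular algebraic cuspidal representation. The conjectures of P. Deligne \cite{De79} and D. Blasius \cite{Bl} predict that all critical values of all finite order twists $L(s,\Pi,\wedge^2\otimes\eta)$ are algebraic multiples of just two periods, up to explicit Gauss sums and powers of $2\pi\bi$. Relations of this kind have been proved for $\GL_N\times\GL_{N-1}$ \cite{LLS}, for $\GL_N\times\GL_N$ over fields containing a CM field \cite{JLLS}, and for standard $L$-functions of symplectic type \cite{JLST}. An application of (3) to standard $L$-functions is announced in \cite{JLS}. For the exterior square in general rank, the closest result known to us is that of H. Grobner \cite{Gr}, on the residue at $s=1$ when $\Pi$ is of symplectic type. Functoriality would not reduce the question to a regular algebraic representation: the middle Hodge number of $\wedge^2\Pi$ is $n$, which exceeds $1$ once $N\ge4$. Two \textbf{problems} stand in the way:
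\begin{itemize}
\item Realize the Bump--Friedberg integral as a modular symbol at each critical point, and show that its archimedean factor is nonzero.
\item Determine exactly how this factor depends on the critical point.
\end{itemize}

We solve both over totally real fields. The method comes from the work of B. Lin and F. Tian \cite{LT} on the Friedberg--Jacquet integral (see also \cite{CJLT}). They write a test vector as a product of fundamental equivariant polynomials, observe that only the Cartan component of such a product can lie in the induced representation, and evaluate it in a second model of the period. Two things change in our setting:
\begin{enumerate}
\item the cusp form is paired with an \textbf{Eisenstein class}, so the polynomials depend on a covector as well as on a matrix;
\item the second model is the \textbf{open orbit} integral of \cite{JLS}. It absorbs the polynomial completely and leaves us with Stade's spherical integral.
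\end{enumerate}
The use of open orbit integrals to pass between weights is due to J.-S. Li, D. Liu and B. Sun \cite{LLS}, who translate to the trivial coefficient system and then apply \cite{Su}. We translate further, to a spherical vector, so that one formula gives both the non-vanishing and the period relation. The Eisenstein class is that of \cite{No,BKL}, in the de Rham form of \cite{BCG}.

\subsection{Cohomological representations and critical points}

Let $F$ be totally real of degree $d$, and let $\Pi$ be a regular algebraic cuspidal representation of $G(\A_F)$ with central character $\omega_\Pi$. Thus $\Pi_\infty\otimes E_\mu^\vee$ has nonzero relative Lie algebra cohomology for an algebraic representation $E_\mu=\bigotimes_{v\mid\infty}E_{\mu_v}$. By \cite{Cl} there is $w\in\Z$ with $\mu_{v,i}+\mu_{v,N+1-i}=w$ for all $v,i$, and
\begin{equation}\label{eq:pi}
\Pi_v\otimes\abs{\det}^{-w/2}\simeq
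\begin{cases}D_{\ell_1}\times\dots\times D_{\ell_n},&N\text{ even},\\
D_{\ell_1}\times\dots\times D_{\ell_n}\times\sgn^{\varepsilon_v+1+w/2},&N\text{ odd}.\end{cases}
\end{equation}
Here $\ell_i=\mu_{v,i}-\mu_{v,N+1-i}+N+1-2i$, the discrete series $D_\ell$ has lowest weight $\ell+1$, and $\varepsilon_v\in\{0,1\}$. Global $L$-functions are written without archimedean factors. Local factors are those of the local Langlands correspondence.

Let $\chi,\eta$ be Hecke characters of finite order. The parameter of $\wedge^2\Pi_v\otimes\abs{\cdot}^{-w}$ consists of $n$ copies of $\sgn^{w+N}$ and $b-n$ two-dimensional pieces. These have indices $\ell_i\pm\ell_j$ ($i<j$), together with the $\ell_i$ when $N$ is odd. Hence $s_2\in\Z$ is critical for $L(s,\Pi,\wedge^2\otimes\eta)$ and lies to the right of the center exactly when, for all $v\mid\infty$,
\begin{equation}\label{eq:crit2}
1\le s_2+w\le1+\mu_{v,i}-\mu_{v,i+1}\quad(1\le i<r),\qquad\eta_v(-1)=(-1)^{s_2+N}.
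\end{equation}
We then call $(s_2,\eta)$ \emph{right critical}. The remaining critical pairs $(s,\eta)$ are \emph{left critical}; they are those for which $(1-s,\eta^{-1})$ is right critical for $\Pi^\vee$. Likewise, $s_1$ is critical for $L(s,\Pi\otimes\chi)$ and not to the left of the center exactly when
\begin{equation}\label{eq:crit1}
p:=1-\kappa-s_1\in\Z,\quad\mu_{v,r}\ge p\ge\mu_{v,r+1},\quad s_1+\tfrac w2\ge\tfrac12,\quad\chi_v(-1)=(-1)^{p+\varepsilon_v}.
\end{equation}
For even $N$ the last equation is no restriction, and it defines $\varepsilon=(\varepsilon_v)_v$.

A critical pair $(s,\eta)$ is called \emph{exceptional} if all of the following hold:
\begin{equation}\label{eq:exc}
4\mid N,\qquad s+w\in\{0,1\},\qquad\Pi^\vee\simeq\Pi\otimes\eta\abs{\cdot}^{-w},\qquad\omega_\Pi\cdot(\eta\abs{\cdot}^{-w})^n=1.
\end{equation}

\subsection{Galois twists and periods}

Let $\psi=\psi_\Q\circ\mathrm{tr}_{F/\Q}$ be the standard additive character, so that $\psi_v(x)=e^{2\pi\bi x}$ at real places. For $\sigma\in\mathrm{Aut}(\C)$ define $u_\sigma\in\widehat\Z^\times$ by $\sigma(\psi_f(x))=\psi_f(u_\sigma x)$. Gauss sums are normalized so that
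\[
\sigma(\CG(\eta))={}^\sigma\eta(u_\sigma)\,\CG({}^\sigma\eta),
\]
and $\CG(\omega_\Pi)$ is that of the finite order part of $\omega_\Pi$.

The twist ${}^\sigma\Pi$ is again regular algebraic and cuspidal, and its weights $\mu_v$ are a permutation of those of $\Pi$ \cite{Cl}. The signs of $\chi_v$, $\eta_v$ and $\omega_{\Pi,v}$ do not change, so $\varepsilon$ and the conditions \eqref{eq:crit2}, \eqref{eq:crit1} are preserved. We call a quantity $A(\Pi,\chi,\eta)$ \emph{equivariant} if $\sigma(A(\Pi,\chi,\eta))=A({}^\sigma\Pi,{}^\sigma\chi,{}^\sigma\eta)$ for every $\sigma$. It then lies in the number field $\Q(\Pi,\chi,\eta)$.

We write $\mathrm p^\varepsilon(\Pi)$ for the bottom degree Betti--Whittaker period \cite{RS} attached to the archimedean cocycle of Subsection \ref{ss:cocycle}. Its definition is recalled in \eqref{eq:period}.

\subsection{Algebraicity and period relations}

For $s_1,s_2,\chi,\eta$ as above, put
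\begin{equation}\label{eq:xi}
\xi=\omega_\Pi\,\chi^{r-n}\eta^n\abs{\cdot}^{(r-n)s_1+ns_2-r}.
\end{equation}

\begin{thm}[Main Theorem]\label{thm:main}
There is a constant $c_\mu\ne0$, depending only on $F$, $N$ and the multiset $\{\mu_v\}$, with the following property. Let $(s_2,\eta)$ be right critical and not exceptional, and let $(s_1,\chi)$ satisfy \eqref{eq:crit1}. If $N$ is odd, assume $\xi\ne1$. Then
\[
\frac{L(s_1,\Pi\otimes\chi)\,L(s_2,\Pi,\wedge^2\otimes\eta)}
{(2\pi\bi)^{d(r(s_1-\kappa)+bs_2)}\,\CG(\chi)^r\,\CG(\eta)^b\cdot c_\mu\,\CG(\omega_\Pi)\,\mathrm p^\varepsilon(\Pi)}
\]
is equivariant.
\end{thm}

\begin{thm}\label{thm:blasius}
If $N$ is even, assume that $L(s_1,\Pi\otimes\chi)\ne0$ for some pair satisfying \eqref{eq:crit1}. Let $(s,\eta)$ and $(s',\eta')$ be non-exceptional critical pairs, both right critical or both left critical. Put $e=b$ in the first case and $e=b-n$ in the second. Then both $L$-values below are finite and nonzero, and
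\[
\frac{L(s,\Pi,\wedge^2\otimes\eta)}{(2\pi\bi)^{de(s-s')}\,\CG(\eta/\eta')^{e}\,L(s',\Pi,\wedge^2\otimes\eta')}
\]
is equivariant. In particular it lies in $\Q(\Pi,\eta,\eta')$.
\end{thm}

The numbers $b$ and $b-n$ are the dimensions of the eigenspaces of complex conjugation on the exterior square of the motive of $\Pi$, so these are the exponents predicted in \cite{De79,Bl}. If $\Pi$ is a transfer from $\mathrm{Sp}_{2n}$, Theorem \ref{thm:blasius} applies without further hypothesis to the twisted adjoint $L$-function.

\begin{rk}
We record the limits of these results. The hypothesis for even $N$ holds whenever $\mu_{v,n}>\mu_{v,n+1}$ for all $v$, for example whenever $w$ is odd. Indeed there is then a critical $s_1$ with $s_1+w/2\ge1$, and \cite{JS76} applies. Otherwise the hypothesis asks for one twist with nonzero central value, which is expected but not proved here. We prove nothing about exceptional pairs; for them the Eisenstein form that one would need is not closed. Finally, the periods are automorphic, and we do not compare them with Deligne's motivic periods.
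\end{rk}

\section{Bump--Friedberg Integrals and Linear Models}

Let $Y$ be the dual of $V^+$, viewed as a space of columns. Over a local field put
\[
(h\Phi)(y)=\Phi(h^{-1}y),\qquad\widehat\Phi(x)=\int_Y\Phi(y)\psi(-xy)\,dy,\qquad\theta^*(h)=\theta(h)\abs{\det h_+}^{-1}.
\]
Then
\begin{equation}\label{eq:equiv}
\Psi(hW,\widehat{h\Phi})=\theta^*(h)^{-1}\Psi(W,\widehat\Phi).
\end{equation}

\subsection{Another model at a real place}

Let $\bar B$ be the lower triangular Borel subgroup and $\rho_i=\frac{N+1}2-i$. For characters $\nu=(\nu_1,\dots,\nu_N)$ of $\R^\times$, let $I(\nu)$ be the space of smooth functions on $G(\R)$ with
\[
f(\mathbf bg)=\prod_i\nu_i(\mathbf b_{ii})\abs{\mathbf b_{ii}}^{-\rho_i}f(g)\qquad(\mathbf b\in\bar B).
\]
Let $W_f(g)=\int_Uf(ug)\psi^{-1}(u)\,du$ be the Jacquet integral, holomorphically continued in $\nu$. For $\bff=\sum_jf_j\otimes\Phi_j\in I(\nu)\otimes\CS(Y)$, write
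\[
\Psi^*(\bff;\zeta)=\sum_j\Psi(W_{f_j},\widehat\Phi_j).
\]

Number the standard basis vectors of $V^\pm$ as $e_k^\pm$, and put $y_k=y(e_k^+)$. Let $z$ be the matrix with rows
\[
z_k=e_k^++e_k^-,\quad z_{N+1-k}=e_k^+-e_k^-\quad(k\le n),\qquad z_r=e_r^+\ \text{ if $N$ is odd}.
\]
The stabilizer in $H$ of the flag $\bar Bz$ is the torus $T$ of rank $r$ acting by one scalar on each pair $e_k^+,e_k^-$, and by a scalar on $e_r^+$ if $N$ is odd. With $y_0={}^t(1,\dots,1)$, the point $(z,y_0)$ has an open, free orbit under $\bar B\times H$. Define
\[
\Lambda(\bff;\zeta)=\int_H\bff(zh,h^{-1}y_0)\,\theta^*(h)\,dh .
\]
We let $a$ run over the indices $i$ and the pairs $(i,j)$ with $i<j$, and we put
\[
\beta_i=\zeta_1\nu_i,\qquad\beta_{ij}=\zeta_2\nu_i\nu_j,\qquad\Sigma=\{i\le r\}\cup\{(i,j):i<j,\ i+j\le N+1\}.
\]
The set $\Sigma$ contains $r$ single indices and $b$ pairs. Write $\gamma(\beta)=\gamma(0,\beta,\psi)$ for Tate's factor.

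\begin{thm}[{\cite[Theorems 1.1, 1.5 and 1.6]{JLS}}]\label{thm:JLS}
\
\begin{enumerate}
\item The integral $\Psi^*(\bff;\zeta)$ converges absolutely if $\Re(\zeta_1\nu_i)>0$ and $\Re(\zeta_2\nu_i^2)>0$ for all $i$. If the restriction of $\bff$ to $\mathrm O(N)\times Y$ is fixed, it is holomorphic there and continues meromorphically in $(\nu,\zeta)$. The same holds for $p$-adic principal series.
\item Let $\mathcal D$ be the domain $\Re\,\nu_1<\dots<\Re\,\nu_N$, $0<\Re(\zeta_1\nu_i)<1$, $0<\Re(\zeta_2\nu_i^2)<1$. On $\mathcal D$ the integral $\Lambda$ converges absolutely, and
\begin{equation}\label{eq:MF}
\Lambda(\bff;\zeta)=\mathsf e(\nu,\zeta)\prod_{a\in\Sigma}\gamma(\beta_a)\cdot\Psi^*(\bff;\zeta).
\end{equation}
Here $\mathsf e(\nu,\zeta)$ is a nonzero constant times a product of values of the $\nu_i,\zeta_1,\zeta_2$ at fixed nonzero rational numbers.
\end{enumerate}
\end{thm}

To match notation, note that $\Lambda$ is the left side of \cite[(1.23)]{JLS} after the substitution $h\mapsto{}^th^{-1}$. Thus \eqref{eq:MF} is the product of that identity with \cite[Theorem 1.6]{JLS}. The factor $\mathsf e$ absorbs the signs in those statements and the change from one rational base point of the open orbit to another. A ramified $\zeta_1$ is reached by twisting with $\sgn(\det)$.

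\subsection{Test vectors at the finite places}

We now take $\zeta_1=\chi\abs{\cdot}^{s_1}$ and $\zeta_2=\eta\abs{\cdot}^{s_2}$ as in Theorem \ref{thm:main}. On the center of $G$ we have $\omega_\Pi\theta^*=\xi$. All $p$-adic measures are normalized to take rational values on compact open sets. For a Whittaker function on $G(\A_f)$ or $G(F_v)$, put
\[
{}^\sigma W(g)=\sigma\big(W(\mathrm{diag}(u_\sigma^{1-N},\dots,u_\sigma^{-1},1)g)\big).
\]

The next lemma uses the orbit analysis of \cite[Section 2]{LT}.

\begin{lemma}\label{lem:bruhat}
Let $N$ be even and let $\Pi_v$ be unramified. If there is a nonzero linear form on $\Pi_v$ transforming under $H(F_v)$ by $(\theta_v^*)^{-1}$, then $\Pi_v^\vee\simeq\Pi_v\otimes\eta_v\abs{\cdot}^{-w}$.
\end{lemma}

\begin{proof}
Write $\Pi_v=\chi_1\times\dots\times\chi_N$. Then $\abs{\Re\,\chi_i-w/2}<1/2$ by \cite{JS81}.

The orbits of $H$ on the flag variety are indexed by involutions of $\{1,\dots,N\}$ whose fixed points carry signs, equally many of each kind; see \cite[Section 3]{Ma} and \cite[Section 2.2]{LT}. The stabilizer of an orbit contains the diagonal matrices that are constant on the cycles. A $2$-cycle contributes its entry to both blocks of $H$, and a fixed point to the block given by its sign.

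By Mackey theory, on the stabilizer of some orbit the inducing character times $\theta^*$ equals a quotient of modulus characters. For a $2$-cycle $(i,j)$ this gives $\chi_i\chi_j\eta_v\in\abs{\cdot}^{\Z}$, because $\rho_i+\rho_j\in\Z$. For a fixed point $i$ it gives that $\chi_i\chi_v$ or $\chi_i\eta_v\chi_v^{-1}$, according to the sign, lies in $\abs{\cdot}^{\frac12\Z}$. The bounds on $\Re\,\chi_i$ force these powers to be $\abs{\cdot}^w$ and $\abs{\cdot}^{w/2}$ respectively. After pairing off fixed points of opposite signs, all the characters fall into pairs with $\chi_i\chi_j\eta_v=\abs{\cdot}^w$.
\end{proof}

\begin{prop}\label{prop:finite}
Under the hypotheses of Theorem \ref{thm:main}, there are a finite set $S$ of finite places, outside which $\Pi,\chi,\eta,\psi$ are unramified, and data $W_v,\Phi_v$ for $v\in S$ such that:
\begin{enumerate}
\item $\Phi_v(0)=\widehat\Phi_v(0)=0$ for some $v\in S$;
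\item $\Psi_S=\prod_{v\in S}\Psi(W_v,\widehat\Phi_v)$ is holomorphic and nonzero at $(s_1,s_2)$;
\item $\sigma$ carries $\CG(\omega_\Pi)\CG(\chi)^r\CG(\eta)^b\,\Psi_S$ to the same quantity formed with ${}^\sigma\Pi$, ${}^\sigma\chi$, ${}^\sigma\eta$, ${}^\sigma W_v$ and $\sigma\circ\Phi_v$.
\end{enumerate}
\end{prop}

\begin{proof}
At any finite place, the Kirillov model contains a $W_v$ whose restriction to the mirabolic subgroup is the bump function on $U$ times a small compact open subgroup. Take $\widehat\Phi_v$ to be the characteristic function of a sufficiently small neighborhood of $e_N$. Then $\Psi(W_v,\widehat\Phi_v)$ is a nonzero constant and $\widehat\Phi_v(0)=0$. We use these data at all places of $S$ except one, called $v_0$.

Suppose that $\xi\ne1$. Choose a finite place $v_0$ and a central element $t\in F_{v_0}^\times$ with $\xi(t)\ne1$, and replace the above $\Phi_{v_0}$ by $\Phi_{v_0}-t\Phi_{v_0}$. Then (1) holds. By \eqref{eq:equiv} the integral is multiplied by $1-\xi(t)^{-1}\ne0$.

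Suppose that $\xi=1$, so that $N$ is even. Absolute values give $s_2+w=1$. At a real place, \eqref{eq:pi} and \eqref{eq:crit2} give $\xi_v(-1)=(-1)^n$, so $4\mid N$. As the pair is not exceptional, strong multiplicity one provides an unramified $v_0$ at which the conclusion of Lemma \ref{lem:bruhat} fails. All the integrals at $v_0$ converge near $(s_1,s_2)$, by Theorem \ref{thm:JLS}(1) and the bound on exponents used above. Assume that they vanish whenever $\Phi(0)=\widehat\Phi(0)=0$. On the subspace $\widehat\Phi(0)=0$ we then have $\Psi(W,\widehat\Phi)=\Phi(0)\lambda(W)$ for a linear form $\lambda$. It is nonzero by the first paragraph, and it transforms by $(\theta^*)^{-1}$ by \eqref{eq:equiv}. This contradicts Lemma \ref{lem:bruhat}. So (1) and (2) can be arranged.

For (3), each local integral is a series in $q_v^{-(s_1-\kappa)}$ and $q_v^{-s_2}$, where $q_v$ is the residue cardinality. By the asymptotics of Whittaker functions it represents a rational function. It and its conjugate converge near our point, where both variables are rational. We may therefore apply $\sigma$ term by term. We have $\sigma(\widehat\Phi(x))=\widehat{\sigma\Phi}(u_\sigma x)$. Substitute $h\mapsto t^{-1}h$ with $t=\mathrm{diag}(u_\sigma^N,\dots,u_\sigma)$. Since $\det t_o/\det t_e=u_\sigma^r$ and $\det t_e=u_\sigma^b$, we get
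\[
\sigma\big(\Psi(W_v,\widehat\Phi_v)\big)={}^\sigma(\omega_\Pi\chi^r\eta^b)_v(u_\sigma)^{-1}\,\Psi({}^\sigma W_v,\widehat{\sigma\Phi_v}).
\]
The Gauss sums cancel the product of these factors over $S$.
\end{proof}

\section{Cohomological Vectors in the Induced Representation}\label{sec:coh}

In this Section and the next we fix a real place and drop it from the notation. We write $\pi$ for $\Pi_v$, and $x^m$ for the algebraic characters of $\R^\times$.

\subsection{Some reductions}

For dominant $\lambda\in\Z^N$, realize $E_\lambda$ as the space of regular functions on $G(\C)$ with $P(\mathbf bg)=\lambda(\mathbf b)P(g)$ for $\mathbf b\in\bar B$, where $\lambda(\mathbf b)=\prod\mathbf b_{ii}^{\lambda_i}$. Put
\[
\lambda^0=(r,\dots,2,1,-1,-2,\dots,-n),\qquad\lambda=\mu+\lambda^0,
\]
\[
\nu_i^0=\begin{cases}\sgn^\varepsilon\abs{\cdot}^{\kappa-1},&i\le r,\\ \sgn^\varepsilon\abs{\cdot}^{\kappa},&i>r,\end{cases}\qquad\nu_i=\nu_i^0x^{\lambda_i}.
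\]
Then $\Re\,\nu_i=\mu_i+\rho_i$, and $\lambda_i-\lambda_{N+1-i}=\ell_i+1$ for $i\le n$. Let $f^0\in I(\nu^0)$ restrict to $\det^\varepsilon$ on $\mathrm O(N)$. For $P\in E_\lambda$ we have $f^0P\in I(\nu)$.

\begin{lemma}\label{lem:whit}
For every $f\in I(\nu)$, the function $W_f$ lies in the Whittaker model $\CW(\pi)$.
\end{lemma}

\begin{proof}
We have $\nu_i/\nu_{N+1-i}=x^{\ell_i}\sgn$ for $i\le n$, and $\nu_r=\sgn^{\varepsilon+1+w/2}\abs{\cdot}^{w/2}$ if $N$ is odd. By \eqref{eq:pi}, $\pi$ is therefore a constituent of $I(\nu)$, and so it is the unique generic one. The real parts of the $\nu_i$ decrease strictly, so $I(\nu)$ is the contragredient of a standard module. The generic constituent of a standard module is a submodule \cite[Theorem 6.2]{Vo}. Hence $\pi$ is a quotient of $I(\nu)$. The Whittaker functional on $I(\nu)$ is unique up to scalars, so it factors through $\pi$.
\end{proof}

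Let $J$ be the antidiagonal permutation matrix and $O=\{g\in G(\C):g\,{}^tg=J\}$. This variety has two components, each a torsor under $\SO_N(\C)$ acting on the right. It contains the matrix $z'$ with rows
\[
z'_k=\frac{e_k^++\bi e_k^-}{\sqrt2},\quad z'_{N+1-k}=\frac{e_k^+-\bi e_k^-}{\sqrt2}\quad(k\le n),\qquad z'_r=e_r^+\ \text{ if $N$ is odd}.
\]
For odd $N$ we replace $O$ by the component of $z'$. Let $B_J=\bar B\cap\SO(J)$. Let $\tau_\lambda$ be the space of regular functions on $O$ that transform by $\lambda$ under left translation by $B_J$.

The following lemma is the Cartan component argument of \cite[Section 3.5]{LT}, adapted to a real place.

\begin{lemma}\label{lem:cartan}
The restriction map $E_\lambda\to\tau_\lambda$ is surjective, and $W_{f^0P}$ depends only on $P|_O$.
\end{lemma}

\begin{proof}
By the Borel--Weil theorem, each component of $O$ contributes one irreducible $\SO(N)$-module to $\tau_\lambda$. For even $N$ the two modules are inequivalent. In all cases the extreme weights, taken together, are the signed permutations of $(\ell_1+1,\dots,\ell_n+1)$. We call these weights the vertices. The functions in $E_\lambda$ have no common zero, so restriction is surjective.

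A cocharacter of $\SO(N)$ with coordinates $h_1>\dots>h_n>0$ is regular for $G$. Hence the $\SO(N)$-weights of $E_\lambda$ lie in the convex hull of the vertices, and each vertex has multiplicity one. All weights in the kernel of restriction are therefore strictly shorter than a vertex. On the other hand, Frobenius reciprocity and \eqref{eq:pi} show that every $\SO(N)$-type of $\pi$ has a weight $(k_i)$ with $\abs{k_i}\ge\ell_i+1$ for all $i$. So the $\SO(N)$-map $P\mapsto W_{f^0P}\in\CW(\pi)$ kills that kernel.
\end{proof}

\subsection{Some equivariant polynomials}

For $p,q\in\Z$ put $\vartheta_{p,q}(h)=(\det h_o/\det h_e)^p(\det h_e)^q$. A regular function $\phi$ on $G\times Y$ has \emph{type} $(\lambda,p,q)$, for an arbitrary dominant $\lambda$, if
\begin{equation}\label{eq:type}
\phi(\mathbf bgh,h^{-1}y)=\lambda(\mathbf b)\,\vartheta_{p,q}(h)\,\phi(g,y)\qquad(\mathbf b\in\bar B,\ h\in H).
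\end{equation}
To a type we attach the integers $m_i=\lambda_i-p$ and $m_{ij}=\lambda_i+\lambda_j-q$. We call the type \emph{admissible} if $m_a\ge0$ for $a\in\Sigma$ and $m_a\le0$ for $a\notin\Sigma$. Since $\lambda$ is dominant, it is enough to check this on the $N+1$ \emph{boundary indices}
\[
r,\qquad r+1,\qquad(k,N+1-k)\ \ (1\le k\le n),\qquad(k+1,N+1-k)\ \ (1\le k<r).
\]

\begin{prop}\label{prop:poly}
For every admissible type there is a function $\phi$ of that type, defined over $\Q$, such that $\phi(z,y)$ is a nonzero rational multiple of $\prod_{k=1}^ry_k^{d_k}$. Here $d_k=m_{k,N+1-k}$ for $k\le n$, and $d_r=m_r$ if $N$ is odd.
\end{prop}

\begin{proof}
Let $g_{[k]}$ be the exterior product of the first $k$ rows of $g$, and let $\varpi_k=(1^k,0^{N-k})$. Let $\iota$ act by $\pm1$ on $V^\pm$, and let $\pr^\pm$ be the projections onto the top exterior powers of $V^\pm$. The following polynomials satisfy \eqref{eq:type} with the indicated weights and characters:
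\[
\begin{array}{lll}
A_k=g_{[k]}\wedge\iota g_{[N-k]}\quad(1\le k<n),&\varpi_k+\varpi_{N-k},&\det h;\\[2pt]
B_k=(y\lrcorner\, g_{[k]})\wedge\iota g_{[N+1-k]}\quad(1\le k<r),&\varpi_k+\varpi_{N+1-k},&\det h;\\[2pt]
B_r=\pr^-(y\lrcorner\, g_{[n+1]}),&\varpi_{n+1},&\det h_-;\\[2pt]
C^-=\pr^-g_{[n]},&\varpi_n,&\det h_-;\\[2pt]
C^+=\pr^+g_{[r]},&\varpi_r,&\det h_+.
\end{array}
\]
Since $\iota z_k=z_{N+1-k}$, the values $A_k(z)$ and $C^\pm(z)$ are nonzero, and $B_k(z,y)$ is a nonzero multiple of $y_k$.

Each of these $N+1$ polynomials has exactly one nonzero boundary value:
\begin{itemize}
\item $m_{k+1,N+1-k}=-1$ for $A_k$, and $m_{k,N+1-k}=1$ for $B_k$ with $k\le n$;
\item if $N$ is even, $m_r=1$ for $C^+$ and $m_{r+1}=-1$ for $C^-$;
\item if $N$ is odd, $m_r=1$ for $B_r$, $m_{r,r+1}=-1$ for $C^-$, and $m_{r+1}=-1$ for $C^+$.
\end{itemize}
The boundary values determine a type up to an integral multiple of the type of $\det g$. So we may take for $\phi$ the product of these polynomials, with the absolute boundary values as exponents, times a power of $\det g$.
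\end{proof}

We use two such functions. The type $(\lambda^0,0,r-n-1)$ is admissible with all $d_k=1$, and we call its function $\phi^0$. Next put
\[
p=1-\kappa-s_1,\qquad q=1-s_2.
\]
The inequalities in \eqref{eq:crit2} and \eqref{eq:crit1} show that $(\mu,p,q)$ is admissible, and we call its function $\phi_\mu$. It is a homogeneous polynomial on $Y$ with values in $E_\mu$. Note that
\begin{equation}\label{eq:theta}
\theta^*=\vartheta_{p,q}^{-1}\quad\text{on }H(\R)^0.
\end{equation}

\subsection{Construction of the cohomological vector}\label{ss:cocycle}

Let $\fp$ be the space of symmetric matrices and $\fp_H=\fp\cap\mathrm{Lie}\,H$. The dimension of $\fp_H$ is $b+r$, and we fix a volume element $\vol$ on it. Let $K_H=H\cap\mathrm O(N)$.

There are $b$ pairs $i\le j$ with $i+j\le N$. For $g\in O$ with rows $g_i$, put
\[
\alpha(g)=(\det g)^{n+1}\bigwedge_{i\le j,\ i+j\le N}\big(X\mapsto g_iX\,{}^tg_j\big)\in\textstyle\bigwedge^b\fp_\C^*.
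\]
Each of the linear forms kills the scalar matrices. Left translation by $B_J$ acts triangularly on them. For $i\le n$, the index $i$ occurs $N+1-i$ times among the pairs and the index $N+1-i$ occurs $i-1$ times. Since $\lambda^0_i-\lambda^0_{N+1-i}=N+2-2i$, it follows that $\alpha$ is an $\SO(N)$-map $\bigwedge^b\fp\to\tau_{\lambda^0}$. By Lemma \ref{lem:cartan} we can define
\[
\Xi^\varepsilon:\textstyle\bigwedge^b\fp\otimes E_\mu\to\CW(\pi),\qquad X\otimes P\mapsto W_{f^0\widetilde P},
\]
where $\widetilde P\in E_\lambda$ is any extension of the product $\alpha(X)\cdot P|_O$.

This is an $\SO(N)$-equivariant cochain. As $\pi$ is essentially unitary and has the infinitesimal character of $E_\mu$, it is a cocycle, and its class vanishes only if it does \cite[II.3.1]{BW}. Theorem \ref{thm:arch} will show that it is nonzero. The degree $b$ is the bottom degree of the cohomology, which has dimension $1$ there for odd $N$ and $2$ for even $N$ \cite[Lemme 3.14]{Cl}. For even $N$, the nontrivial element of $\mathrm O(N)/\SO(N)$ acts on $\Xi^\varepsilon$ by $(-1)^{n+1+\varepsilon}$, independently of $\mu$.

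We pair $\Xi^\varepsilon$ with the Mathai--Quillen form \cite{MQ,BCG}. Give the trivial bundle with fiber $Y(\R)$ over $H(\R)^0/K_H^0$ the metric $\abs{h^{-1}y}$ and its canonical metric connection. Its Mathai--Quillen form $\Th$ is a closed $H(\R)^0$-invariant $r$-form on the total space, with fiber integral $1$. Let $\Th(y)$ be its pullback by the constant section $y$. At the base point, $\Th(y)\in\bigwedge^r\fp_H^*$ is $e^{-\pi\abs y^2}$ times a polynomial in $y$. At the point $h$ it is given by $\Th(h^{-1}y)$ in the left invariant frame.

Define the \emph{test vector} $\mathbf w\in\CW(\pi)\otimes\CS(Y)$ by
\begin{equation}\label{eq:w}
\Xi^\varepsilon\big(\,\cdot\otimes\phi_\mu(\cdot,y)\big)\big|_{\fp_H}\wedge\Th(y)=\mathbf w(y)\,\vol .
\end{equation}

\begin{thm}\label{thm:vector}
Let $\phi=\phi^0\phi_\mu$. There is a constant $c\ne0$, depending only on $N$, such that
\[
\mathbf w(y)=c\,W_{f^0\phi(\cdot,y)}\,e^{-\pi\abs y^2}.
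\]
\end{thm}

\begin{proof}
By the definition of $\Xi^\varepsilon$ and Lemma \ref{lem:cartan}, it suffices to prove
\begin{equation}\label{eq:key}
\alpha(g)|_{\fp_H}\wedge\Th(y)=c\,\phi^0(g,y)\,e^{-\pi\abs y^2}\,\vol\qquad(g\in O).
\end{equation}
After removal of the Gaussian, both sides transform in the same way under $B_J$ and are invariant under $K_H^0(\C)$. The matrix $z'$ lies in $\bar BzH(\C)$ and defines a flag whose stabilizer in $K_H^0(\C)$ is finite. The dimension $\binom r2+\binom n2$ of $K_H$ is that of the flag variety of $\SO(N)$. Hence $B_Jz'K_H^0(\C)$ is dense in the component of $z'$, and on that component it is enough to treat $g=z'$.

For $X=(X^+,X^-)\in\fp_H$, the linear forms in $\alpha(z')$ are, up to nonzero scalars,
\[
X^+_{ij}-X^-_{ij}\ \ (i\le j\le n),\qquad X^+_{ij}+X^-_{ij}\ \ (i<j\le n),\qquad X^+_{ir}\ \ (i\le n,\ N\text{ odd}).
\]
They are independent, and their common kernel is $\mathrm{Lie}\,T$. So the left side of \eqref{eq:key} is a nonzero multiple of the value of $\Th(y)$ on a basis of $\mathrm{Lie}\,T$. Over $T(\R)^0$ the bundle with its connection is trivial. There $\Th=\pm\bigwedge_ke^{-\pi v_k^2}dv_k$ with $v_k=t_k^{-1}y_k$, so this value is $\pm y_1\cdots y_r\,e^{-\pi\abs y^2}$. By Proposition \ref{prop:poly}, $\phi^0(z',y)$ is also a nonzero multiple of $y_1\cdots y_r$.

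For even $N$, the second component is reached by the substitution $(g,y)\mapsto(gh,h^{-1}y)$ with $h\in K_H$. It multiplies $\phi^0$ by $\det h_+$. On the left, the factor $(\det g)^{n+1}$ contributes $(\det h)^{n+1}$, the orientation of $Y$ contributes $\det h_+$, and the orientation of $\fp_H$ contributes $(\det h)^{n+1}$. The two sides again agree.
\end{proof}

\section{Non-vanishing of Archimedean Local Integrals}

We first show that multiplication by an equivariant polynomial changes the integral by an explicit factor. Write $(u)_m=u(u+1)\cdots(u+m-1)$.

\begin{prop}\label{prop:translate}
Let $\phi$ be a nonzero function of admissible type $(\lambda,p,q)$, defined over $\Q$. Let $\nu^0,\zeta^0$ be arbitrary, with $\beta^0_a=\abs{\cdot}^{u_a}$ up to a sign character. Put $\zeta=(\zeta_1^0x^{-p},\zeta_2^0x^{-q})$. There is $R\in\Q^\times$, depending only on $\phi$, such that for $\bff\in I(\nu^0)\otimes\CS(Y)$,
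\[
\Psi^*(\phi\bff;\zeta)=R\prod_{a\in\Sigma}\frac{(u_a)_{m_a}}{(2\pi\bi)^{m_a}}\cdot\Psi^*(\bff;\zeta^0)
\]
as meromorphic functions of the parameters.
\end{prop}

\begin{proof}
Let $\bff$ vary with fixed restriction to $\mathrm O(N)\times Y$. Then $\phi\bff$ is a family of the same kind for $\nu_i=\nu_i^0x^{\lambda_i}$. By \eqref{eq:type} we have, at the level of integrands,
\begin{equation}\label{eq:shift}
\Lambda(\phi\bff;\zeta)=\phi(z,y_0)\,\Lambda(\bff;\zeta^0),
\end{equation}
and $\phi(z,y_0)\in\Q^\times$ because the orbit of $(z,y_0)$ is dense.

The left side thus converges absolutely both for $(\nu,\zeta)\in\mathcal D$ and for $(\nu^0,\zeta^0)\in\mathcal D$. By H\"older's inequality it converges, and is holomorphic, on the convex hull of these two tubes. So \eqref{eq:MF} for $\phi\bff$ extends to the second tube, and there we may apply \eqref{eq:MF} to both sides of \eqref{eq:shift}.

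The ratio of the two factors $\mathsf e$ is a product of values of algebraic characters at rational numbers. Moreover $\beta_a=\beta_a^0x^{m_a}$. Integration by parts in Tate's functional equation gives $\gamma(\beta)/\gamma(\beta x)=u/(2\pi\bi)$ when $\beta=\abs{\cdot}^u$ up to a sign character. This proves the formula on an open set, and Theorem \ref{thm:JLS}(1) extends it.
\end{proof}

We return to the notation of Section \ref{sec:coh}. Let $\Psi_v(t_1,t_2)$ be the integral $\Psi(W,\widehat\Phi)$, extended linearly to the test vector $\mathbf w$, with $\zeta_1=\chi_v\abs{\cdot}^{s_1+t_1}$ and $\zeta_2=\eta_v\abs{\cdot}^{s_2+t_2}$.

\begin{thm}\label{thm:arch}
The function $\Psi_v$ is holomorphic at the origin, and
\[
\Psi_v(0,0)=c(\mu)\,R(\mu,s_1,s_2)\,(2\pi\bi)^{-r(s_1-\kappa)-bs_2}.
\]
Here $c(\mu)\in\C^\times$ depends only on $\mu$, and $R(\mu,s_1,s_2)\in\Q^\times$ depends only on $\mu,s_1,s_2$.
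\end{thm}

\begin{proof}
Changing $\varepsilon$ multiplies both $\mathbf w$ and $\theta$ by $\sgn(\det)$, so we may assume $\varepsilon=0$. By Theorem \ref{thm:vector}, $\Psi_v=c\,\Psi^*(\phi\bff^0;\zeta)$ with $\bff^0=f^0\otimes e^{-\pi\abs y^2}$. The function $\phi$ has type $(\lambda,p,q+r-n-1)$. The sign conditions in \eqref{eq:crit2} and \eqref{eq:crit1} say precisely that the characters $\zeta^0$ of Proposition \ref{prop:translate} are unramified:
\[
\zeta_1^0=\abs{\cdot}^{1-\kappa+t_1},\qquad\zeta_2^0=\abs{\cdot}^{1-2\kappa+t_2}.
\]
Consequently
\[
u_i=t_1+\begin{cases}0,&i\le r,\\1,&i>r,\end{cases}\qquad
u_{ij}=t_2+\begin{cases}-1,&i<j\le r,\\0,&i\le r<j,\\1,&r<i<j.\end{cases}
\]
The exponents of $\nu^0$ are weakly increasing, so the Jacquet integral $W_{f^0}$ is a nonzero spherical Whittaker function. Stade's theorem \cite[Theorem 3.3]{St} gives
\[
\Psi^*(\bff^0;\zeta^0)=c'\prod_{\text{all }a}\Gamma_\R(u_a),\qquad\Gamma_\R(u)=\pi^{-u/2}\Gamma(u/2),
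\]
where $c'\ne0$ depends only on $N$. Near the origin this is $t_1^{-r}t_2^{-b}$ times a nowhere vanishing holomorphic function that depends only on $N$.

Now let $a\in\Sigma$. At the origin $u_a\in\{0,-1\}$, while $u_a+m_a$ is one of the integers
\[
(\mu_i-p)+(r+1-i),\qquad(\mu_i+\mu_j-q)+(N+2-i-j).
\]
These are at least $1$, since $(\mu,p,q)$ is admissible. So each $(u_a)_{m_a}$ has a simple zero at the origin, with integral derivative. Their product vanishes to order exactly $r$ in $t_1$ and $b$ in $t_2$, and it cancels the pole. Finally, $\sum_{a\in\Sigma}m_a$ equals $r(s_1-\kappa)+bs_2$ plus an integer that depends only on $\mu$. The theorem follows from Proposition \ref{prop:translate}.
\end{proof}

\section{Rationality of Critical Values}

\subsection{Eisenstein classes}

Let $m=rd$, and regard $\CV=Y(F)$ as a $\Q$-vector space of dimension $m$. Put $X=\prod_{v\mid\infty}H(\R)^0/K_H^0$ and $\bar X=X/\R_+$, where $\R_+$ acts by scalar matrices. The product of the local Mathai--Quillen forms is a closed $m$-form $\Th$ on $X\times\CV_\R$.

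Let $\Phi\in\CS(Y(\A_f))$ satisfy $\Phi(0)=\widehat\Phi(0)=0$. Let $\Gamma$ be a torsion-free congruence subgroup of $H(F)\cap H(F_\infty)^0$ that fixes $\Phi$. For $l\ge0$ define, by integration along the fibers of $X\to\bar X$,
\[
\Eis_l(\Phi)=\int_{\R_+}\sum_{y\in\CV}\Phi(y)\,\Th(y)\otimes y^l .
\]
The sum decays rapidly at one end of $\R_+$ because $\Phi(0)=0$. It does so at the other end by Poisson summation, because $\widehat\Phi(0)=0$. Thus $\Eis_l(\Phi)$ is a closed $(m-1)$-form of moderate growth on $\Gamma\backslash\bar X$, with values in $\Sym^l\CV_\C$.

The next result is essentially known \cite{No,BKL,BCG}. We give the argument of \cite{BKL} in our normalization.

\begin{prop}\label{prop:eis}
For $\sigma\in\mathrm{Aut}(\C)$ we have $\sigma[\Eis_l(\Phi)]=[\Eis_l(\sigma\circ\Phi)]$ in $H^{m-1}(\Gamma\backslash\bar X,\Sym^l\CV_\C)$.
\end{prop}

\begin{proof}
By linearity, assume that $\Phi$ is nonzero and $\Q$-valued. Let $D\subset\CV$ be its support and $\mathfrak L\subset\CV$ its lattice of periods. Consider the torus bundle $\mathcal T=(\Gamma\ltimes\mathfrak L)\backslash(\bar X\times\CV_\R)$ over $\Gamma\backslash\bar X$, and the image $\mathcal Z\subset\mathcal T$ of $\bar X\times D$. Let $M_l=\bigoplus_{j\le l}\Sym^j\CV$, on which $y\in\mathfrak L$ acts through multiplication by $\exp y$. This is a rational local system on $\mathcal T$.

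With $y'$ as coordinate on $\CV_\R$, put
\[
P_l=\int_{\R_+}\sum_{y\in D}\Phi(y)\,\Th(y-y')\otimes\sum_{j\le l}\frac{y^j}{j!}.
\]
As above, this is a closed $(m-1)$-form on $\mathcal T\setminus\mathcal Z$ with values in $M_l\otimes\C$. Near $y'=y\in D$ it differs by a smooth form from the single term indexed by $y$. Since $\Th$ has fiber integral $1$, its residue there is $\pm\Phi(y)\sum_{j\le l}y^j/j!$, which is rational. By the Gysin sequence, $\delta_l=\sigma[P_l]-[P_l]$ comes from $H^{m-1}(\mathcal T,M_l\otimes\C)$.

The cohomology $H^i(\mathfrak L,M_l)$ of a fiber is computed by the truncated Koszul complex $\bigwedge^\bullet\CV^*\otimes M_l$. The untruncated complex is exact in degrees below $m$. So for $i<m$ the cohomology is concentrated in polynomial degree $l$, and truncation $M_{l+1}\to M_l$ induces zero on it. By the Leray spectral sequence, the map $H^{m-1}(\mathcal T,M_{l+m})\to H^{m-1}(\mathcal T,M_l)$ is zero. As $\delta_l$ is the image of $\delta_{l+m}$, it vanishes, and $[P_l]$ is rational.

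Since $0\notin D$, we can restrict $P_l$ to the section $y'=0$. Its component of polynomial degree $l$ is then $\Eis_l(\Phi)/l!$.
\end{proof}

\subsection{Global modular symbols}

Let $\mathcal X=G(F)\backslash G(\A)/\R_+\SO(N)^dK_f$ for a small compact open subgroup $K_f$. For $W\in\CW(\Pi_f)^{K_f}$, the cusp forms with Whittaker functions $W\otimes\bigotimes_v\Xi^{\varepsilon_v}(X_v\otimes P_v)$ are the components of a closed $bd$-form $\Xi(W)$ on $\mathcal X$ with values in $E_\mu^\vee$. This form is rapidly decreasing, so it has a class in $H_c^{bd}(\mathcal X,E_\mu^\vee)$ \cite[Theorem 5.2]{Bo}.

These classes fill the part of $H^{bd}_c$ on which the Hecke algebra acts as on $\Pi_f$ and the component group acts by the character found in Subsection \ref{ss:cocycle}. Any $\sigma$ carries this part to the corresponding one for ${}^\sigma\Pi$ and the same $\varepsilon$. The Betti--Whittaker periods are nonzero numbers such that
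\begin{equation}\label{eq:period}
\sigma\Big(\frac{[\Xi(W)]}{\mathrm p^\varepsilon(\Pi)}\Big)=\frac{[\Xi({}^\sigma W)]}{\mathrm p^\varepsilon({}^\sigma\Pi)}
\end{equation}
for all $W$ and $\sigma$. For these standard facts see \cite{Cl,RS} and \cite[Section 6]{LLS}.

Take $W=\bigotimes W_v$ and $\Phi=\bigotimes\Phi_v$, with the data of Proposition \ref{prop:finite} at $S$ and the normalized unramified data elsewhere. Write $\bigotimes_{v\mid\infty}\mathbf w_v=\sum_jW_j\otimes\Phi_j$, and let $\varphi_j$ be the cusp form with Whittaker function $W_j\otimes W$. Define
\[
Z(t_1,t_2)=\sum_j\int_{H(F)\backslash H(\A)}\varphi_j(h)\sum_{y\in Y(F)}(\Phi_j\otimes\Phi)(h^{-1}y)\,\theta^*(h)\,dh,
\]
where $\zeta_1=\chi\abs{\cdot}^{s_1+t_1}$ and $\zeta_2=\eta\abs{\cdot}^{s_2+t_2}$. Because $\Phi(0)=\widehat\Phi(0)=0$, the inner sum decays rapidly in both directions along the center. The cusp forms decay rapidly modulo the center. Hence $Z$ is entire.

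\begin{prop}\label{prop:symbol}
There is a constant $c_1\ne0$, depending only on $F$ and $N$, such that $\sigma$ carries $Z(0,0)/(c_1\mathrm p^\varepsilon(\Pi))$ to the same quantity formed with the conjugate data.
\end{prop}

\begin{proof}
The product $\phi_\mu=\prod_v\phi_{\mu_v}$ is a homogeneous polynomial on $\CV_\C$, of some degree $l$, with values in $E_\mu$. We view it as a linear map $\Sym^l\CV_\C\to E_\mu$. It is equivariant for every $\Gamma$ as above, because totally positive units have norm $1$. Its factors are defined over $\Q$, so $\sigma$ carries it to $\phi_{{}^\sigma\mu}$.

Fix $y\in\CV$ and pair $\Xi(W)$ with the constant vector $\phi_\mu(\cdot,y)$. At the point $h\in H(F_\infty)^0$ this amounts to evaluating the cocycle on
\[
h^{-1}\phi_\mu(\cdot,y)=\theta^*(h)\,\phi_\mu(\cdot,h^{-1}y),
\]
where we used \eqref{eq:type} and \eqref{eq:theta}. By \eqref{eq:w}, the integrand of $Z(0,0)$ on $H(F_\infty)^0$ is therefore, up to a fixed sign, the top degree form $\sum_y\Phi(y)\langle\Xi(W),\phi_\mu(\cdot,y)\rangle\wedge\Th(y)$.

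Write $H(\A)=\bigsqcup_iH(F)H(F_\infty)^0h_iK'$ with $h_i\in H(\A_f)$ and $K'$ a small compact open subgroup fixing all the data. The form $\Xi(W)$ descends to $\bar X$. Integrating first over $\R_+$ gives
\[
Z(0,0)=c_1\vol(K')\sum_i\theta^*(h_i)\int_{\Gamma_i\backslash\bar X}\big\langle\Xi(h_iW),\phi_\mu(\Eis_l(h_i\Phi))\big\rangle,
\]
with $\Gamma_i=H(F)\cap H(F_\infty)^0h_iK'h_i^{-1}$. Here $\dim\bar X=bd+m-1$, and the maps $\Gamma_i\backslash\bar X\to\mathcal X$ are proper.

By \cite{Bo}, each $\Xi(h_iW)$ differs from a compactly supported closed form by the differential of a rapidly decreasing form. Since $\Eis_l$ is closed and of moderate growth, each integral is the Poincar\'e pairing of the two classes. This pairing commutes with $\sigma$, and so do the values $\theta^*(h_i)$. Now apply \eqref{eq:period} and Proposition \ref{prop:eis}.
\end{proof}

\subsection{Finishing the proofs}

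\begin{proof}[Proof of Theorem \ref{thm:main}]
Poisson summation turns $\theta^*(h)\sum_y(\Phi_j\otimes\Phi)(h^{-1}y)$ into a constant times $\theta(h)\sum_{x\ne0}(\widehat\Phi_j\otimes\widehat\Phi)(xh)$. So $Z$ is a sum of global Bump--Friedberg integrals. The unfolding and the unramified computation of \cite{BF} are unaffected by the twists. They give
\[
Z(t_1,t_2)=c_2\prod_{v\mid\infty}\Psi_v(t_1,t_2)\cdot\Psi_S\cdot L^S(s_1+t_1,\Pi\otimes\chi)\,L^S(s_2+t_2,\Pi,\wedge^2\otimes\eta),
\]
where $c_2\ne0$ depends only on $F$ and $N$. This holds for large real parts, and then everywhere by continuation.

By Theorem \ref{thm:arch} and Proposition \ref{prop:finite}, the local factors are holomorphic and nonzero at the origin. Taking $t_1$ generic shows that the exterior square $L$-function is holomorphic at $s_2$. Hence we may put $t_1=t_2=0$.

The products $\prod_vc(\mu_v)$ and $\prod_vR(\mu_v,s_1,s_2)$ do not change when the $\mu_v$ are permuted, and the second is rational. Propositions \ref{prop:finite}(3) and \ref{prop:symbol} now give the theorem for partial $L$-functions, with $c_\mu=c_1/(c_2\prod_vc(\mu_v))$.

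At $v\in S$, the local $L$-factors are finite and nonzero at $s_1$ and $s_2$. This is because $s_1+w/2\ge1/2$, $s_2+w\ge1$, and $\Pi_v\otimes\abs{\det}^{-w/2}$ is unitary and generic. They are equivariant by the compatibility of the local Langlands correspondence with $\mathrm{Aut}(\C)$ \cite{He}. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blasius}]
Suppose first that both pairs are right critical. The values are nonzero by absolute convergence if $s+w\ge2$, and by \cite{Sh97} if $s+w=1$. If $N$ is even, take the pair $(s_1,\chi)$ of the hypothesis. If $N$ is odd, take $s_1=1-w/2$. Among the infinitely many $\chi$ with the signs in \eqref{eq:crit1}, choose one with $\xi\ne1$ for both pairs. Then $L(s_1,\Pi\otimes\chi)\ne0$ by \cite{JS76}. In either case, divide the two instances of Theorem \ref{thm:main}.

Suppose now that both pairs are left critical. Since $\Pi^\vee\simeq\overline\Pi\otimes\abs{\det}^{-w}$, the first case applies to $\Pi^\vee$, $(1-s,\eta^{-1})$ and $(1-s',\eta'^{-1})$. By \cite{Sh90,CST,She} we have the functional equation
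\[
L(s,\Pi,\wedge^2\otimes\eta)=\epsilon_f(s,\eta)\prod_{v\mid\infty}\gamma_v(s,\eta)\cdot L(1-s,\Pi^\vee,\wedge^2\otimes\eta^{-1}),
\]
with the local factors of the Langlands parameters.

At a left critical point, each of the $b-n$ two-dimensional pieces of the parameter contributes an element of $\Q^\times(2\pi\bi)^{2(s+w)-1}$ to $\gamma_v$. Each of the $n$ characters contributes an element of $\Q^\times(2\pi\bi)^{s+w-1}$. The rational factors depend only on $\mu_v$ and $s$.

The determinant of the parameter of $\wedge^2\Pi\otimes\eta$ is $\omega_\Pi^{N-1}\eta^{2b-n}$. The Galois equivariance of local constants \cite{De73} and their dependence on $\psi$ show that $\epsilon_f(s,\eta)/(\epsilon_f(s',\eta')\,\CG(\eta/\eta')^{2b-n})$ is equivariant. Thus the functional equation contributes the exponent $2b-n$ to both $(2\pi\bi)^{d(s-s')}$ and $\CG(\eta/\eta')$, while the first case contributes $-b$. The total is $b-n$, as asserted.
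\end{proof}

\end{document}
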